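\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Prob}{Pr}
\newcommand{\bs}{\boldsymbol}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}
\numberwithin{equation}{section}

\begin{document}
\title{Clusters of primes in prescribed residue classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is conjectured that every pattern of $m$ reduced residue classes modulo $q$ is taken, in order, by infinitely many strings of $m$ consecutive primes. Shiu proved this for constant patterns. We show that, for each $m$, the conjecture holds for all patterns and all prime moduli $q$, with at most $e^{O(m)}$ exceptional moduli. More precisely: (1) outside such an exceptional set, every pattern has positive upper density among the primes; (2) the strings can instead be taken of bounded diameter, with given translates of each prime squarefree; (3) when $m=2$, at most one prime modulus is exceptional in (1).
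\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Maynard \cite{may} and Tao, if $\{h_1,\ldots,h_k\}$ is admissible and $k$ is large in terms of $m$, then infinitely often $m$ of the numbers $n+h_i$ are prime. Baker and Pollack \cite{bp} located such clusters in short intervals, Beatty sequences and other sets, and arranged for given translates $p-b$ of each prime to be squarefree. In results of this kind the same condition is placed on every prime of the cluster, because the sieve does not reveal which of the $n+h_i$ are prime.

Here we place a different condition on each prime. Let $p_1<p_2<\cdots$ be the primes. A \emph{pattern} of length $m$ modulo $q$ is a vector $\bs a=(a_1,\ldots,a_m)$ of reduced residue classes modulo $q$. Let $\pi(x;q,\bs a)$ count the $p_j\le x$ with
\begin{equation}\label{pat}
p_{j+i-1}\equiv a_i \pmod q\qquad(1\le i\le m).
\end{equation}
The study of these counts goes back at least to Knapowski and Tur\'an \cite{kt}. One expects that $\pi(x;q,\bs a)\sim\pi(x)/\phi(q)^m$, with the secondary terms predicted by Lemke Oliver and Soundararajan \cite{los}.

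Much less has been proved. Shiu \cite{shiu} showed that constant patterns occur infinitely often. Banks, Freiberg and Turnage-Butterbaugh \cite{bft} obtained them in bounded intervals, and Maynard \cite{dense} obtained them with positive density. When $\phi(q)=2$, a few other patterns must occur because a constant string has to end. For large squarefree $q$, Lau \cite{lau} showed that a small positive proportion of the patterns of length $m$ occur infinitely often; for $m=2$ his proportion is about $1/2016$. As far as we are aware, it has not been known whether there exists a modulus with $\phi(q)>2$ to which all patterns of length $2$ occur infinitely often.

We shall prove that all patterns of length $m$ occur, with positive upper density, to every sufficiently large prime modulus. Squarefree translates can be carried through the argument at little cost. Part (i) of the next definition is from \cite{bp}.

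\begin{dfn}
(i) A finite set $\mc R$ of nonzero integers is \emph{reasonable} if, for each prime $p$, some reduced class modulo $p^2$ contains no element of $\mc R$.

(ii) A pattern $\bs a$ modulo $q$ is \emph{compatible with} $\mc R$ if each class $a_i$ contains an integer $v$ such that $p^2\nmid v-b$ for all $p\mid q$ and $b\in\mc R$.
\end{dfn}

Fix a reasonable set $\mc R$ with $r\ge0$ elements. Every pattern is compatible with $\mc R$ if $\mc R$ is empty, or if $q$ is a prime exceeding $r$.

Let $N$ be large and $\mc L=\log N$. We write $T(N,H;q,\bs a)$ for the number of $p_j\in(N,3N]$ satisfying \eqref{pat} and
\begin{equation}\label{side}
p_{j+m-1}-p_j<H,\qquad p_{j+i-1}-b\ \text{ is squarefree}\quad(1\le i\le m,\ b\in\mc R).
\end{equation}
Below, $C$ is a positive absolute constant.

\begin{thm}\label{thm1}
For each $m\ge2$ there are positive integers $k,s\le e^{Cm}$ with the following property. Let $q_1,\ldots,q_s$ be pairwise coprime, and let $\bs a_\ell$ be a pattern of length $m$ modulo $q_\ell$ compatible with $\mc R$, for $1\le\ell\le s$. Then there are positive constants $H_0$ and $\eta$ such that, for all large $N$,
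\begin{equation}\label{main}
\sum_{\ell=1}^s T(N,H;q_\ell,\bs a_\ell)\gg \frac{NH^{k-1}}{\mc L^k}\qquad(H_0\le H\le\eta\mc L).
\end{equation}
\end{thm}

The point is that $s$ does not depend on the moduli. The two ends of the range of $H$ give our first two applications.

\begin{thm}\label{thm2}
Let $m\ge2$. For all primes $q$, with fewer than $e^{Cm}$ exceptions, every pattern $\bs a$ of length $m$ modulo $q$ satisfies
\begin{equation}\label{dens}
\limsup_{x\to\infty}\frac{\pi(x;q,\bs a)}{\pi(x)}>0.
\end{equation}
The same holds for every modulus $q$ coprime to a certain positive integer $q_0(m)$.
\end{thm}

\begin{thm}\label{thm3}
Let $m\ge2$. For all primes $q$, with fewer than $r+e^{Cm}$ exceptions, and every pattern $\bs a$ of length $m$ modulo $q$, there is an $H$ such that \eqref{pat} and \eqref{side} hold for infinitely many $j$.
\end{thm}

For pairs of consecutive primes we come within one prime modulus of the conjecture.

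\begin{thm}\label{thm4}
When $m=2$, Theorem \ref{thm1} holds with $s=2$. In particular, if $(q,q')=1$ and $\bs a$, $\bs a'$ are patterns of length $2$ modulo $q$, $q'$, then for large $x$
\begin{equation}\label{two}
\pi(x;q,\bs a)+\pi(x;q',\bs a')\gg\pi(x).
\end{equation}
Hence, for every prime $q$ with at most one exception, and for all $a_1,a_2$ coprime to $q$, the set of $j$ with
\[p_j\equiv a_1,\qquad p_{j+1}\equiv a_2\pmod q\]
has positive upper density.
\end{thm}

For example, either all sixteen pairs of final decimal digits have positive upper density among consecutive primes, or all thirty-six pairs of reduced classes modulo $7$ do. We cannot say which. As in Heath-Brown's theorem on primitive roots \cite{hb}, the exceptions are counted but not located, and the conjecture remains open for each individually named modulus with $\phi(q)>2$. A result of similar shape on normalized prime gaps is due to Pintz \cite{pintz}.

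The underlying idea is simple. We do not know which $m$ of the $n+h_i$ will be prime, so we reserve one modulus $q_\ell$ for each possibility. By the Chinese remainder theorem we can choose the $h_i$ so that each $m$-element subset displays the pattern $\bs a_\ell$ to its own modulus. Whichever subset the sieve selects, one of the patterns occurs. This would need $\binom km$ moduli. To manage with fewer, we bound the correlations of pairs of primes, following Banks, Freiberg and Maynard \cite{bfm}. Theorem \ref{thm4} requires primes in two out of four parts of the tuple. A result of that type was first proved by Merikoski \cite{mer}, using Chen's sieve. We prove the quantitative form that we need by a different method, based on Kloosterman fractions \cite{dfi}. Positive density comes from averaging over tuples, as in \cite{gpy,dense}.

Throughout,
\[\theta=10^{-4},\qquad D_0=\frac{\log\mc L}{\log\log\mc L},\]
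and $\e\le\theta/4$ is a sufficiently small positive absolute constant. The constants implied in $O(\e)$ and $O(\e^{1/2})$ are absolute and independent of $\e$. Other implied constants may depend on $k$, $\e$, $\mc R$, the moduli $q_\ell$ and our fixed smooth functions. We write $P^-(n)$ for the least prime factor of $n$, $\tau_j$ for the $j$-fold divisor function, and $e(y)=e^{2\pi\ii y}$.

\section{Proof of Theorem \ref{thm1}}

We need the Maynard--Tao sieve with some uniformity in the tuple.

\begin{dfn}
Let $\mc H=\{h_1<\cdots<h_k\}$ be a set of integers in $[1,\mc L]$, and put $\Delta=\prod_{i<j}(h_j-h_i)$. The triple $(\mc H,W,\nu)$ is a \emph{frame} if $W\le\mc L^{k^2}$ is a positive integer divisible by each prime $p\le D_0$ and each prime $p\mid\Delta$, and
\[(\nu+h_i,W)=1\qquad(1\le i\le k).\]
\end{dfn}

All estimates below are uniform in the frame. For real $F\in C_c^\infty(\mb R^k)$, let
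\[\lambda_F(\bs d)=\mu(d_1)\cdots\mu(d_k)\,F\Big(\frac{\log d_1}{\mc L},\ldots,\frac{\log d_k}{\mc L}\Big),\qquad
\Lambda_F(n)=\sum_{d_i\mid n+h_i\,\forall i}\lambda_F(\bs d),\]
and
\[I(F)=\int_{[0,\infty)^k}(\partial_1\cdots\partial_kF)^2 .\]
For $S\subset\{1,\ldots,k\}$, let $F^S$ be the function of $k-|S|$ variables obtained by putting $t_i=0$ for $i\in S$. We say that $F$ has \emph{level} $\rho$ if it vanishes at all points of $[0,\infty)^k$ with $\sum t_i>\rho$. Put
\[B=\frac{\phi(W)}W\,\mc L.\]

Our first two lemmas are versions of results in \cite[Section 4]{poly}. We give the proofs in order to exhibit the uniformity.

\begin{lem}\label{lem1}
Let $W\le N$ be divisible by every prime $p\le D_0$, and let $f(d)=d$ or $f(d)=\phi(d)$. Then
\[\sideset{}{'}\sum_{\bs d,\bs d'}\frac{\lambda_F(\bs d)\lambda_F(\bs d')}{\prod_i f([d_i,d_i'])}=(I(F)+o(1))B^{-k},\]
where the dash requires $W,[d_1,d_1'],\ldots,[d_k,d_k']$ to be pairwise coprime. This is uniform in $W$, and in any family of $F$ with a common compact support and a common bound for each derivative.
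\end{lem}

\begin{proof}
By Fourier inversion,
\begin{equation}\label{four}
F(\bs t)=\int_{\mb R^k}\widetilde F(\bs\xi)\prod_je^{-(1+\ii\xi_j)t_j}\,d\bs\xi,
\end{equation}
where $\widetilde F$ decays rapidly, uniformly in the family. Put $z_j=(1+\ii\xi_j)/\mc L$ and $z_j'=(1+\ii\xi_j')/\mc L$. Our sum is $\iint\widetilde F(\bs\xi)\widetilde F(\bs\xi')E\,d\bs\xi\,d\bs\xi'$, where
\[E=\prod_{p\nmid W}\Bigg(1-\sum_{j=1}^k\frac{p^{-z_j}+p^{-z_j'}-p^{-z_j-z_j'}}{f(p)}\Bigg)\ll\mc L^{3k}.\]
We may therefore restrict to $|\xi_j|,|\xi_j'|\le\mc L^{1/2}$.

Let $\zeta_W$ be the zeta function with the Euler factors at $p\mid W$ removed. Since $\sum_{p\mid W}(\log p)/p\ll\log\mc L$, we have $\zeta_W(1+z)=(1+o(1))\phi(W)/(Wz)$ for $\Re z>0$ and $z\ll\mc L^{-1/2}$. Every prime in $E$ exceeds $D_0$, so
\[E=(1+o(1))\prod_j\frac{\zeta_W(1+z_j+z_j')}{\zeta_W(1+z_j)\zeta_W(1+z_j')}
=\frac{1+o(1)}{B^k}\prod_j\frac{(1+\ii\xi_j)(1+\ii\xi_j')}{2+\ii\xi_j+\ii\xi_j'}.\]
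The integral of the last product against $\widetilde F(\bs\xi)\widetilde F(\bs\xi')$ over $\mb R^{2k}$ converges absolutely. It equals $I(F)$, as we see by differentiating \eqref{four}, squaring and integrating.
\end{proof}

Fix a smooth $\psi\ge0$ supported in $[1,2]$ with integral $1$. Given a frame, write
\[\langle g\rangle=\frac{WB^k}N\sum_{n\equiv\nu\md W}\psi(n/N)g(n).\]
Let $X_i(n)$ be $1$ if $n+h_i$ is prime and $0$ otherwise.

\begin{lem}\label{lem2}
Let $F$ be fixed, of level $1/3$, and let $1\le i\le k$.
\begin{enumerate}
\item[(a)] We have $\langle\Lambda_F^2\rangle=I(F)+o(1)$.
\item[(b)] For fixed $0<\delta\le1/4$,
\[\big\langle\Lambda_F^2\,1_{P^-(n+h_i)\le N^\delta}\big\rangle\le\delta^2I(\partial_iF)+o(1).\]
\item[(c)] If $F$ has level $\theta$, then $\langle\Lambda_F^2X_i\rangle=I(F^{\{i\}})+o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Expand the square. By the definition of a frame, the conditions
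\[n\equiv\nu\pmod W,\qquad[d_j,d_j']\mid n+h_j\quad(1\le j\le k)\]
have no solution unless their moduli are pairwise coprime. In that case they define one class modulo $q=W\prod_j[d_j,d_j']$, on which the sum of $\psi(n/N)$ is $N/q+O(1)$. There are at most $N^{2/3+o(1)}$ pairs $\bs d,\bs d'$, and Lemma \ref{lem1} gives the result.

(b) Let $p\le N^\delta$ divide $n+h_i$. Then $p\nmid W$, and so $p\nmid n+h_j$ for $j\ne i$. Put $y=(\log p)/\mc L$ and
\[F_y(\bs t)=y^{-1}\big(F(\bs t)-F(t_1,\ldots,t_i+y,\ldots,t_k)\big).\]
Pairing $d_i$ with $pd_i$, we get
\[\Lambda_F(n)=y\sum_{\substack{d_j\mid n+h_j\,\forall j\\ p\nmid d_1\cdots d_k}}\lambda_{F_y}(\bs d).\]
The functions $F_y$ have level $1/3$ and form a family of the kind allowed in Lemma \ref{lem1}. Also $I(F_y)\le I(\partial_iF)$ by Cauchy's inequality. The argument for (a), with $pW$ in place of $W$, gives
\[\big\langle\Lambda_F^2\,1_{p\mid n+h_i}\big\rangle\le\frac{y^2}p\big(I(\partial_iF)+o(1)\big)+N^{-1/3+o(1)}\]
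uniformly in $p$. Now sum over $p$, using $\sum_{p\le N^\delta}(\log p)^2/p\sim\delta^2\mc L^2/2$.

(c) Only $d_i=d_i'=1$ contributes. The prime $n+h_i$ then lies in a reduced class to a modulus $q\le N^{3\theta}$, and each $q$ arises at most $\tau_{3k}(q)$ times. Replace each weighted count of primes by
\[\frac1{\phi(q)}\int\psi\Big(\frac{y-h_i}N\Big)\frac{dy}{\log y}.\]
The integral is independent of $q$ and is $(1+o(1))N/\mc L$. The total error is smaller than $N$ by any power of $\mc L$. This follows from the Bombieri--Vinogradov theorem, partial summation and Cauchy's inequality, as in \cite[(5.20)]{may}. We finish with Lemma \ref{lem1} in $k-1$ variables.
\end{proof}

The next choice of $F$ is modelled on that in \cite{may}. The parameter $M$ will be approximately the expected number of primes.

\begin{lem}\label{lem3}
Let $M\ge1$, $k\ge\e^{-1}\exp(M/(\e\theta))$ and $\beta=M/k$. There is an $F$ of level $\theta$, vanishing whenever some $t_i\ge\e$, such that
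\begin{equation}\label{IFS}
I(F^S)=(1+O(\e))\beta^{|S|}\qquad(0\le|S|\le2).
\end{equation}
\end{lem}

\begin{proof}
Put $\kappa=M/(\e\theta)$, $\gamma=\beta^{1/2}/\kappa$ and $t_0=\gamma^2(1-e^{-\kappa})$. Let $g(t)=\gamma/t$ on $[t_0,e^\kappa t_0]$, and $g(t)=0$ elsewhere. Then $e^\kappa t_0<e^\kappa/k\le\e$, and
\[\int g^2=1,\qquad\int g=\beta^{1/2},\qquad\int tg(t)^2\,dt=\frac{\e\theta}k.\]
Let $\Phi(\bs t)=\prod_ig(t_i)$ if $\sum t_i<\theta$, and $\Phi(\bs t)=0$ otherwise. For $|S|\le2$, the integral of $\Phi$ over the variables indexed by $S$ is at most $\beta^{|S|/2}\prod_{i\notin S}g(t_i)$. There is equality when $\sum_{i\notin S}t_i<\theta/2$. By Markov's inequality, this last condition fails with probability at most $2\e$ under the density $\prod_{i\notin S}g(t_i)^2$. Thus
\[(1-2\e)\beta^{|S|}\le\int\Big(\int\Phi\prod_{i\in S}dt_i\Big)^2\prod_{i\notin S}dt_i\le\beta^{|S|}.\]

These integrals are continuous in $\Phi\in L^2([0,1]^k)$. Replace $\Phi$ by a sufficiently close smooth function with compact support in $\{0<t_i<\e\ \forall i,\ \sum t_i<\theta\}$. Take $F(\bs t)=\int_{y_i\ge t_i\,\forall i}\Phi(\bs y)\,d\bs y$, cut off smoothly outside $[0,\infty)^k$ so as to have compact support. The displayed integral is then $I(F^S)$.
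\end{proof}

From now on $F$ is as in Lemma \ref{lem3}. Like Baker and Pollack, we treat the sieve weights as a probability measure. For a given frame, its expectation is
\[\E[g]=\langle\Lambda_F^2\,g\rangle/\langle\Lambda_F^2\rangle.\]
Write $X=X_1+\cdots+X_k$ and $\mc P(n)=\{i:X_i(n)=1\}$. By Lemma \ref{lem2} and \eqref{IFS},
\begin{equation}\label{EX}
\E[X]=(1+O(\e))M.
\end{equation}

For upper bounds we insert a further Selberg sieve. Let $0<\sigma<1$, and let $G\in C_c^\infty(\mb R)$ satisfy $G(0)=1$ and $G(t)=0$ for $t\ge\sigma$. Put
\[A=\int_0^\infty G'(t)^2\,dt,\qquad\Gamma(y)=\sum_{d\mid y}\mu(d)G\Big(\frac{\log d}{\mc L}\Big).\]
By approximating $\max(0,1-t/\sigma)$, we can bring $A$ as close to $1/\sigma$ as we please. Define
\[Y_i(n)=\Gamma(n+h_i)^2\,1_{P^-(n+h_i)>N^\e},\qquad F_S=F^S\prod_{i\in S}G(t_i).\]
Then $X_i\le Y_i$, and $F_S$ has level $\theta+|S|\sigma$. If $P^-(n+h_i)>N^\e$, only $d_i=1$ contributes to $\Lambda_F(n)$. Hence
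\begin{equation}\label{YS}
\Lambda_F^2\prod_{i\in S}Y_i=\Lambda_{F_S}^2\prod_{i\in S}1_{P^-(n+h_i)>N^\e},\qquad I(F_S)=A^{|S|}I(F^S).
\end{equation}
For the present take $\sigma=1/7$ and $A\le7.5$. Lemma \ref{lem2}(a) applies to $F_{\{i,j\}}$, and gives
\begin{equation}\label{EXX}
\E[X_iX_j]\le64\beta^2\qquad(i\ne j).
\end{equation}

The following lemma passes from the sieve to patterns of consecutive primes. It is the only place where the coprimality of the moduli is used.

\begin{lem}\label{lem4}
Let $\chi_1,\ldots,\chi_s$ be maps from $\{1,\ldots,k\}$ to $\{1,\ldots,m\}$. Call $n$ \emph{successful} if $\mc P(n)$ has $m$ successive elements $i_1<\cdots<i_m$ such that, for some $\ell$,
\begin{equation}\label{label}
\chi_\ell(i_j)=j\qquad(1\le j\le m).
\end{equation}
Suppose that $\Prob(n\text{ is successful})\gg1$ for all frames when $N$ is large. Then these values of $k$ and $s$ have the property stated in Theorem \ref{thm1}.
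\end{lem}

\begin{proof}
Write $\bs a_\ell=(a_{\ell,1},\ldots,a_{\ell,m})$, and let
\[Q=\Big(q_1\cdots q_s\prod_{p\le2(r+1)k}p\Big)^2.\]
By the Chinese remainder theorem there are integers $c_1,\ldots,c_k$ with
\begin{gather}
c_i\equiv a_{\ell,\chi_\ell(i)}\pmod{q_\ell}\qquad(1\le\ell\le s),\label{crt}\\
p\nmid c_i,\qquad p^2\nmid c_i-b\qquad(p\mid Q,\ b\in\mc R).\label{loc}
\end{gather}
For \eqref{loc} we use compatibility at the primes dividing some $q_\ell$, and the reasonableness of $\mc R$ at the others.

Put $H_0=kQ$ and let $H_0\le H\le\mc L$. Consider the sets
\begin{equation}\label{tuples}
\mc H=\{h_1<\cdots<h_k\}\subset[1,H],\qquad h_i\equiv c_i\pmod Q.
\end{equation}
There are at least $\binom{\lfloor H/Q\rfloor}k\gg H^k$ of them. Fix one, and let $W$ be the least common multiple of $Q$, the squares of the primes $p\le D_0$, and the primes dividing $\Delta$. Then $W\le\mc L^{k^2}$ for large $N$.

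Call a class $\nu$ modulo $W$ \emph{good} if
\[Q\mid\nu,\qquad(\nu+h_i,W)=1,\qquad p^2\nmid\nu+h_i-b\]
for all $i$, all $b\in\mc R$ and all $p\le D_0$. At the primes dividing $Q$, the first condition implies the other two, by \eqref{loc}. At any other prime $p\mid W$, the proportion of permitted classes is at least
\[1-\frac kp-\frac{rk}{p^2}=\Big(1-\frac1p\Big)^k\big(1+O(p^{-2})\big),\]
and the left side is at least $1/2$. So there are $\gg W(\phi(W)/W)^k$ good classes. Each of them gives a frame.

By Lemma \ref{lem2}(b), we can fix $\delta>0$ so that, with probability $\gg1$ in every frame, $n$ is successful and
\begin{equation}\label{rough}
P^-(n+h)>N^\delta\qquad(h\in\mc H).
\end{equation}
Under \eqref{rough} each $n+h_i$ has boundedly many divisors, so $\Lambda_F(n)\ll1$. Each good class therefore contains $\gg N/(WB^k)$ such integers $n\in[N,2N]$. Summing over the good classes, we obtain $\gg N\mc L^{-k}$ integers $n$.

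We now make two deletions. The upper bound sieve \cite[Theorem 2.2]{hr} shows that, for a set $\mc H'$ of $j$ integers in $[1,\mc L]$,
\begin{equation}\label{ub}
\#\{n\le2N:P^-(n+h)>N^\delta\ \ \forall h\in\mc H'\}\ll\mathfrak S(\mc H')N\mc L^{-j}.
\end{equation}
Here $\mathfrak S(\mc H')=\prod_p(1-\omega_p/p)(1-1/p)^{-j}$, and $\omega_p$ is the number of classes occupied by $\mc H'$ modulo $p$. If $n$ is confined to one class modulo $p^2$, where $D_0<p\le N^{1/4}$, then sifting by the primes other than $p$ gives \eqref{ub} with an extra factor $p^{-2}$. Moreover
\[\mathfrak S(\mc H)\le(\Delta/\phi(\Delta))^k\ll(\log\log\mc L)^k.\]
Thus the number of our $n$ for which some $n+h_i-b$ is divisible by the square of a prime $p>D_0$ is
\[\ll\frac{(\log\log\mc L)^k}{D_0}\,\frac N{\mc L^k}+\sum_{N^{1/4}<p\le(3N)^{1/2}}\Big(\frac N{p^2}+1\Big)=o(N\mc L^{-k}).\]
Delete these $n$, and let $\mc H$ vary subject to \eqref{tuples}. We are left with $\gg N(H/\mc L)^k$ pairs $(n,\mc H)$ in which $Q\mid n$, $n$ is successful, \eqref{rough} holds, and every $n+h_i-b$ is squarefree.

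Next delete the pairs for which $P^-(n+h)>N^\delta$ for some integer $h\in[1,H]\setminus\mc H$. By \eqref{ub} and Gallagher's estimate for sums of singular series \cite{gal}, their number is
\[\ll\frac N{\mc L^{k+1}}\sum_{\substack{\mc H'\subset[1,H]\\|\mc H'|=k+1}}\mathfrak S(\mc H')\ll N\Big(\frac H{\mc L}\Big)^{k+1}.\]
If $H\le\eta\mc L$ with $\eta$ small enough, at least half of the pairs survive.

In a surviving pair, $\mc H$ is determined by $n$, and the primes in $(n,n+H]$ are exactly the $n+h_i$ with $i\in\mc P(n)$. With $i_1,\ldots,i_m$ and $\ell$ as in \eqref{label}, the primes $n+h_{i_1},\ldots,n+h_{i_m}$ are therefore consecutive. By \eqref{crt},
\[n+h_{i_j}\equiv c_{i_j}\equiv a_{\ell,j}\pmod{q_\ell}.\]
So this string is counted by $T(N,H;q_\ell,\bs a_\ell)$. A given string arises from at most $H$ values of $n$, and \eqref{main} follows.
\end{proof}

It remains to choose the maps $\chi_\ell$. Take
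\[M=4m,\qquad k=\big\lceil\e^{-1}\exp(M/(\e\theta))\big\rceil.\]
Write $\log^+y=\max(0,\log y)$ and $w(y)=y+\log^+(1/y)$. Call a subset $\{i_1<\cdots<i_m\}$ of $\{1,\ldots,k\}$ \emph{regular} if
\[\sum_{j=1}^{m-1}w\big(\beta(i_{j+1}-i_j)\big)\le520m.\]

We first show that, with probability at least $\beta/4$, some $m$ successive elements of $\mc P(n)$ form a regular set. Let
\[Z=\sum_{i<j}X_iX_j\log^+\frac1{\beta(j-i)}.\]
By \eqref{EXX},
\[\E[Z]\le64\beta^2k\sum_{d\le1/\beta}\log\frac1{\beta d}\le64\beta k=64M.\]
By \eqref{EX}, the variable $X-M/4-Z/256$ thus has mean at least $M/4$. It never exceeds $k$, so it is positive with probability at least $\beta/4$.

When it is positive, we have $X>m$ and $M+Z<260X$. The sum of $w(\beta(i'-i))$ over successive elements $i<i'$ of $\mc P(n)$ is at most $M+Z$. Now $\mc P(n)$ contains $\lfloor X/m\rfloor\ge X/(2m)$ disjoint strings of $m$ successive elements, so one of these strings is regular.

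Next we construct a random map $\chi$ into $\mb Z/m\mb Z$, which we identify with $\{1,\ldots,m\}$. Choose $\chi(1)$ uniformly. Independently for each $i$, let $\chi(i+1)-\chi(i)$ be $1$ with probability $\beta$ and $0$ otherwise. Given a regular set, put $y_j=\beta(i_{j+1}-i_j)$. We have $\chi(i_j)=j$ for all $j$ provided that $\chi(i_1)=1$ and exactly one increase occurs between each $i_j$ and $i_{j+1}$. Since $\beta\le1/2$, this has probability at least
\[\frac1m\prod_{j=1}^{m-1}y_je^{-2y_j}\ge\frac1m\exp\Big(-2\sum_jw(y_j)\Big)\ge e^{-1041m}.\]

Take $s=\lceil e^{1041m}m\log k\rceil$ independent copies $\chi_1,\ldots,\chi_s$ of $\chi$. The probability that some regular set fails \eqref{label} for every $\ell$ is at most $\binom km\exp(-se^{-1041m})<1$. Fix a choice for which no regular set fails. Then $n$ is successful with probability at least $\beta/4$ in every frame. Since $k,s\le e^{Cm}$, Theorem \ref{thm1} follows from Lemma \ref{lem4}.\hfill$\Box$

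\section{Proof of Theorems \ref{thm2} and \ref{thm3}}

For Theorem \ref{thm2}, take $\mc R$ empty. Call $q$ \emph{exceptional} if $\pi(x;q,\bs a)=o(\pi(x))$ for some pattern $\bs a$ of length $m$ modulo $q$. With $H=\eta\mc L$, Theorem \ref{thm1} gives
\begin{equation}\label{sumdens}
\sum_{\ell=1}^s\pi(3N;q_\ell,\bs a_\ell)\gg\frac N{\mc L}.
\end{equation}
So any family of pairwise coprime exceptional moduli has fewer than $s$ members. In particular, fewer than $s$ primes are exceptional. Let $q_0(m)$ be the product of the members of a maximal such family. No modulus coprime to $q_0(m)$ is exceptional, since it could be added to the family. This proves Theorem \ref{thm2}.

Suppose next that the conclusion of Theorem \ref{thm3} fails for $s$ distinct primes $q_\ell>r$, with patterns $\bs a_\ell$. These patterns are compatible with $\mc R$. For each fixed $H$, all of the counts $T(N,H;q_\ell,\bs a_\ell)$ vanish when $N$ is large. This contradicts \eqref{main} with $H=H_0$. Hence fewer than $r+s$ primes fail, and Theorem \ref{thm3} is proved.\hfill$\Box$

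\section{Lemmas for the proof of Theorem \ref{thm4}}

For Theorem \ref{thm4} we need $A<4$, and hence $\sigma>1/4$. The moduli that appear in $\Lambda_{F_{\{i,j\}}}^2$ then exceed $N$, so the remainders cannot be estimated one at a time. We use the following theorem of Duke, Friedlander and Iwaniec \cite{dfi}; see also \cite[(1.1)]{bc}. A bar denotes the inverse modulo the denominator.

\begin{lem}\label{lem5}
Let $a$ be a nonzero integer, and let $\alpha_u$, $\alpha'_v$ be complex sequences supported on $[U,2U]$, $[V,2V]$, where $U,V\ge1$. For any fixed $\delta>0$,
\[\sum_{(u,v)=1}\alpha_u\alpha'_v\,e\Big(\frac{a\overline u}v\Big)\ll_\delta\|\alpha\|_2\|\alpha'\|_2\,(|a|+UV)^{3/8}(U+V)^{11/48+\delta}.\]
\end{lem}

The deduction below is of the same kind as the application to determinant equations in \cite[Corollary 1]{bc}.

\begin{lem}\label{lem6}
Let $D=N^{0.504}$, $1\le q\le N$ and $c\in\mb Z$. Let $h,h'$ be distinct integers in $[1,\mc L]$, and let $\alpha_u\ll\tau_3(u)$. Then
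\[\sum_{\substack{u,v\le D\\(u,v)=(uv,q)=1}}\alpha_u\alpha_v\Bigg(\sum_{\substack{n\equiv c\md q\\u\mid n+h,\ v\mid n+h'}}\psi\Big(\frac nN\Big)-\frac N{quv}\Bigg)\ll q^3N^{0.998}.\]
\end{lem}

\begin{proof}
Put $\psi_1(t)=\psi(t-h/N)$. By the Chinese remainder theorem and Poisson summation in the variable $n+h$, the expression in parentheses equals
\begin{equation}\label{pois}
\sum_{l\ne0}\frac N{quv}\,\widehat\psi_1\Big(\frac{lN}{quv}\Big)\,e\Big(\frac{l(h-h')\overline{qu}}v\Big)\,e\Big(\frac{l(c+h)\overline{uv}}q\Big).
\end{equation}
Divide the range of $(u,v)$ into $O(\mc L^2)$ boxes $U\le u<2U$, $V\le v<2V$. Divide each box according to the classes of $u$ and $v$ modulo $q$. The last factor in \eqref{pois} is then independent of $u$ and $v$.

Put $L=qUV/N$. Since $\widehat\psi_1$ and its derivatives decay rapidly, uniformly in $h$, we have
\[\frac{\partial^{i+j}}{\partial u^i\,\partial v^j}\Bigg(\frac N{quv}\,\widehat\psi_1\Big(\frac{lN}{quv}\Big)\Bigg)\ll\frac1{U^iV^jL}\Big(1+\frac{|l|}L\Big)^{-2}\qquad(0\le i,j\le1).\]
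Remove this weight by partial summation in $u$ and $v$. Then apply Lemma \ref{lem5} to the variables $qu$ and $v$, with $a=l(h-h')$. Here
\[|a|+qUV\le qUV(1+|l|/L),\]
and the product of the two norms is at most $DN^{o(1)}$. Summing over the boxes and classes, we obtain the bound
\[N^{o(1)}q^2D\,(qD^2)^{3/8}(qD)^{11/48}\,\sup_{L>0}\ \sum_{l\ne0}\frac1L\Big(1+\frac{|l|}L\Big)^{-13/8}.\]
The supremum is finite, by comparison with an integral. The lemma follows, because $D^{95/48}=N^{0.9975}$.
\end{proof}

We now redefine $\Gamma$, $Y_i$ and $F_S$ by fixing a function $G$ with
\[\sigma=0.252,\qquad A\le3.97.\]
This is possible since $1/0.252<3.969$.

\begin{lem}\label{lem7}
There is a number $K_\e\ge1$, independent of $k$ and $M$, such that $X_i\le Y_i\le K_\e$ on $[N,2N]$. For large $N$ we have
\begin{align}
\E[Y_i]&=(A+O(\e))\beta,\label{EY}\\
\E[Y_iY_j]&\le(A^2+O(\e))\beta^2\qquad(i\ne j).\label{EYY}
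\end{align}
\end{lem}

\begin{proof}
If $Y_i(n)\ne0$, then $n+h_i$ has at most $2/\e$ prime factors. This gives the first assertion.

The function $F_{\{i\}}$ has level $\theta+\sigma<1/3$, and
\[I(\partial_iF_{\{i\}})=I(F^{\{i\}})\int_0^\infty G''(t)^2\,dt.\]
So \eqref{EY} follows from \eqref{YS}, \eqref{IFS} and parts (a) and (b) of Lemma \ref{lem2}, with $\delta=\e$.

By \eqref{YS} and \eqref{IFS}, the bound \eqref{EYY} will follow from
\begin{equation}\label{beyond}
\big\langle\Lambda_{F_{\{i,j\}}}^2\big\rangle=I(F_{\{i,j\}})+o(1).
\end{equation}
We can write $\Gamma(y)^2=\sum_{u\mid y}\alpha_u$, where $\alpha_u\ll\tau_3(u)$ and $\alpha_u=0$ for $u>N^{2\sigma}=D$. Expand the square in \eqref{beyond} as in the proof of Lemma \ref{lem2}(a), and fix the $d_l,d_l'$ with $l\ne i,j$. There are at most $N^{2\theta+o(1)}$ choices. Each choice that contributes confines $n$ to a class modulo
\[q=W\prod_{l\ne i,j}[d_l,d_l']\le N^{2\theta+o(1)}.\]
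What remains is a sum over $u\mid n+h_i$ and $v\mid n+h_j$ with weight $\alpha_u\alpha_v$, in which $u,v,q$ are necessarily pairwise coprime. Apply Lemma \ref{lem6}. The main terms add up to $N/W$ times the sum in Lemma \ref{lem1} for $F_{\{i,j\}}$. The errors add up to at most $N^{0.998+8\theta+o(1)}\ll N^{0.999}$. This proves \eqref{beyond}.
\end{proof}

\section{Proof of Theorem \ref{thm4}}

Take $M=K_\e/\e$, and let $k$ be the least multiple of $4$ allowed in Lemma \ref{lem3}. Divide $\{1,\ldots,k\}$ into four intervals $\mc K_1,\ldots,\mc K_4$ of equal length, listed from left to right. Put
\[Y^{(j)}=\sum_{i\in\mc K_j}Y_i\qquad(1\le j\le4).\]
By Lemma \ref{lem7},
\[\E[Y^{(j)}]=(A+O(\e))\frac M4\le M,\qquad\E\big[(Y^{(j)})^2\big]\le(A^2+O(\e))\frac{M^2}{16}+K_\e M.\]
The last term comes from the diagonal, where $Y_i^2\le K_\e Y_i$, and it equals $\e M^2$. Hence
\[\E\big[(Y^{(j)}-AM/4)^2\big]=O(\e)M^2.\]
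Cauchy's inequality now gives
\[\E\Big[\max_jY^{(j)}\Big]\le\frac{AM}4+\sum_{j=1}^4\E\Big|Y^{(j)}-\frac{AM}4\Big|\le\Big(\frac A4+O(\e^{1/2})\Big)M.\]
Since $A/4\le0.9925$ and $\e$ is small, we deduce from \eqref{EX} that
\[\E\Big[X-\max_jY^{(j)}\Big]\ge\frac M{200}.\]
The variable here never exceeds $k$, so it is positive with probability at least $\beta/200$. When it is positive, $\mc P(n)$ cannot lie in a single $\mc K_j$, because $X_i\le Y_i$. Thus $\mc P(n)$ has successive elements $i_1<i_2$ lying in different intervals.

Define $\chi_1$ and $\chi_2$ by the table
\[\begin{array}{c|cccc}
&\mc K_1&\mc K_2&\mc K_3&\mc K_4\\\hline
\chi_1&1&1&2&2\\
\chi_2&1&2&1&2
\end{array}\]
If $i_1\in\mc K_1\cup\mc K_2$ and $i_2\in\mc K_3\cup\mc K_4$, then \eqref{label} holds with $\ell=1$. Otherwise $(i_1,i_2)$ lies in $\mc K_1\times\mc K_2$ or $\mc K_3\times\mc K_4$, and \eqref{label} holds with $\ell=2$. So $n$ is successful with probability at least $\beta/200$ in every frame. Lemma \ref{lem4} gives Theorem \ref{thm1} with $m=s=2$ and with $k$ an absolute constant.

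The bound \eqref{two} is now the case $s=2$ of \eqref{sumdens}. It shows that two distinct prime moduli cannot each have a pattern of length $2$ with density zero, and Theorem \ref{thm4} is proved.\hfill$\Box$

\end{document}
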